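\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Volume Estimates and Rectifiability for the\\ Singular Strata of Brakke Flows}
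\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cM$ be a Brakke flow of $n$-dimensional surfaces in $\dR^N$, with quantitative singular strata $\cS^j_{\eta,r}$. Cheeger, Haslhofer and Naber proved that $\Vol(T_r(\cS^j_{\eta,r})\cap B_1)\le Cr^{N+2-j-\varepsilon}$. We replace the factor $r^{-\varepsilon}$ by a power of $|\log r|$. In contrast with the elliptic theory of Naber and Valtorta, a logarithmic loss is unavoidable: for every $j\le n-2$ we construct a flow for which the volume is at least $c\,r^{N+2-j}|\log r|$. There is no loss for $j\ge n$, and none on a single time slice. We also prove that every stratum $\cS^j$ of every Brakke flow is parabolically $j$-rectifiable, and that the spine of the tangent flows is unique at almost every point of it. As an application, we bound the inverse regularity scale of a $k$-convex flow in the endpoint space $L^{n+1-k}$, uniformly in time.
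\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}

This paper concerns the size and structure of the singular set of mean curvature flow, in the generality of Brakke flows \cite{Br,I1}. These are families of Radon measures $M_t$ on an open subset of $\dR^N$, integer $n$-rectifiable for almost every $t$, such that
\begin{equation}\label{brakke}
\int g\,dM_{t_2}-\int g\,dM_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_tg+\nabla g\cdot H-g|H|^2\big)\,dM_t\,dt
\end{equation}
for all test functions $g\ge0$. White \cite{W1} sorted the points of such a flow by the symmetries of their tangent flows, and showed that the $j$-th stratum $\cS^j$ has parabolic Hausdorff dimension at most $j$. Cheeger, Haslhofer and Naber \cite{CHN} introduced effective versions $\cS^j_{\eta,r}$ of the strata and proved that, for every $\varepsilon>0$,
\begin{equation}\label{chn}
\Vol\big(T_r(\cS^j_{\eta,r})\cap B_1\big)\le C_\varepsilon\, r^{N+2-j-\varepsilon}.
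\end{equation}
For harmonic maps and minimal varifolds, Naber and Valtorta \cite{NV1,NV2} later removed the $\varepsilon$ from the corresponding estimate and proved that the strata are rectifiable. It is natural to expect the same for Brakke flows. We show that rectifiability does hold, but that \eqref{chn} is false with $\varepsilon=0$.

Our first main result, Theorem \ref{t:log}, reduces the loss in \eqref{chn} to a power of $|\log r|$. Our second, Theorem \ref{t:example}, shows that a logarithm is really present. The reason is that Huisken's monotonicity formula at a point only sees the past of that point. A flow can be exactly selfsimilar up to time $0$ and then form new singularities at a geometric sequence of times $t_k\downarrow0$. Our third main result, Theorem \ref{t:sharp}, shows that singularities in the future of a selfsimilar limit are the only possible source of a loss. Theorem \ref{t:rect} gives rectifiability, and Theorem \ref{t:convex} is an application to $k$-convex flows.

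The upper bounds rest on a cone-splitting estimate whose error is the square root of the drop in Gaussian density. This is what a Reifenberg argument needs in the space directions. In the time direction we have no such estimate, because of quasistatic flows. We get around this by projecting to space at some scales and slicing in time at the others, so that only the Euclidean Reifenberg theorem is required.

\subsection{Basic notions}

We follow the notation of \cite{CHN}. Spacetime $\dR^{N,1}$ carries the metric $d((x,t),(y,s))=\max(|x-y|,|t-s|^{1/2})$. Balls $B_r(X)$, tubular neighborhoods $T_r$ and Hausdorff measures $\cH^j$ refer to this metric, $B_r=B_r(0)$, and $\Vol$ is Lebesgue measure. We write $\cB^n_\Lambda(B_2)$ for the integral Brakke flows in $B_2$ with masses at most $\Lambda$, where $1\le n<N$, and we use the same letter for a flow and its spacetime support. The flow $\cM_{X,s}$ is obtained by moving $X$ to the origin and dilating parabolically by $1/s$. A \emph{blowup limit} of a family $\fF\subset\cB^n_\Lambda(B_2)$ is a limit of flows $\cM^\alpha_{X_\alpha,s_\alpha}$ with $\cM^\alpha\in\fF$, $X_\alpha\in\cM^\alpha\cap\overline B_1$ and $s_\alpha\to0$.

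A nonzero flow $\cN$ in $\dR^{N,1}$ is \emph{selfsimilar} if its part in $\{t<0\}$ is invariant under parabolic dilations. Let $V(\cN)$ be the space of translations preserving $\cN_{-1}$, and $d(\cN)=\dim V(\cN)$. The flow is \emph{static} if $\cN_t=\cN_{-1}$ for all $t\in\dR$. Its \emph{spine} is $V(\cN)\times\dR$ if it is static, and $V(\cN)\times\{0\}$ otherwise. It is \emph{$j$-selfsimilar} if the spine has parabolic dimension at least $j$.

Throughout, $0\le j\le n+1$. The stratum $\cS^j(\cM)$ consists of the points at which no tangent flow is $(j+1)$-selfsimilar. Let $d_\cB$ be the pseudometric of \cite{CHN}, which describes weak convergence of the measures $M_t$ in the unit ball at a fixed countable dense set of times in $(-1,1)$. Then $\cS^j_{\eta,r}(\cM)$ is the set of $X\in\cM\cap\overline B_1$ such that
\[
d_\cB(\cM_{X,s},\cN)>\eta\quad\text{for all }s\in[r,1]\text{ and all $(j+1)$-selfsimilar }\cN .
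\]
We put $\cS^j_\eta=\bigcap_r\cS^j_{\eta,r}$. By \cite{CHN}, $\cS^j\cap\overline B_1=\bigcup_\eta\cS^j_\eta$.

\subsection{Quantitative regularity results}

\begin{theorem}\label{t:log}
There are constants $C,Q$, depending only on $\eta,\Lambda,n,N$, such that every $\cM\in\cB^n_\Lambda(B_2)$ satisfies
\begin{equation}\label{e:log}
\Vol\big(T_r(\cS^j_{\eta,r}(\cM))\big)\le C\,r^{N+2-j}\,(1+|\log r|)^Q\qquad(0<r<1).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:example}
Let $0\le j\le n-2$ and $N>n$. There are an integral Brakke flow $\cM$ in $\dR^{N,1}$ with bounded area ratios and constants $\eta,c>0$ such that $\cH^j(\cS^j_\eta(\cM)\cap B_1)=\infty$ and, for all small $r$,
\[
\Vol\big(T_r(\cS^j_\eta(\cM))\cap B_1\big)\ge c\,r^{N+2-j}\,|\log r| .
\]
\end{theorem}

Points $X_a$ with radii $r_a$ are called \emph{separated} if $d(X_a,X_b)\ge\max(r_a,r_b)$ for $a\ne b$.

\begin{theorem}\label{t:sharp}
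Let $\eta>0$ and $\fF\subset\cB^n_\Lambda(B_2)$. There are $\kappa>0$ and $C<\infty$ such that, if $\cM\in\fF$ and the points $X_a\in\cS^j_{\eta,\kappa r_a}(\cM)$ are separated with radii $r_a\le1$, then
\[
\sum_ar_a^j\le C
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] all $X_a$ lie in one time slice;
\item[(b)] $j\ge n$;
\item[(c)] for every selfsimilar blowup limit $\cN$ of $\fF$ with $d(\cN)=j$, the set $\cS^j(\cN)$ has no point with $t>0$.
\end{enumerate}
The constants depend only on $\eta,\Lambda,n,N$ and, in case (c), on $\fF$. In particular, \eqref{e:log} holds with $Q=0$ in cases (b) and (c).
\end{theorem}

A \emph{$j$-plane} is a set $V^j\times\{0\}$ or $V^{j-2}\times\dR$, where the superscript is the dimension of the subspace. A set $G$ is an \emph{$\ell$-Lipschitz graph} over a $j$-plane $W$ if $\dist(Y-X,W)\le\ell\,d(X,Y)$ for all $X,Y\in G$. Following Mattila \cite{Ma}, a set is \emph{parabolically $j$-rectifiable} if, for every $\ell>0$, countably many such graphs cover $\cH^j$-almost all of it.

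\begin{theorem}\label{t:rect}
For every $\cM\in\cB^n_\Lambda(B_2)$, the set $\cS^j(\cM)\cap B_1$ is parabolically $j$-rectifiable. At $\cH^j$-almost every point of it, all tangent flows have the same spine, and this spine is a $j$-plane.
\end{theorem}

The \emph{regularity scale} $r_\cM(X)$ is the supremum of the $r\le1$ such that the flow in $B_r(X)$ is a smooth graph with $|A|\le1/r$; times before the initial time are disregarded. A hypersurface is \emph{$k$-convex} if the sum of its $k$ smallest principal curvatures is nonnegative.

\begin{theorem}\label{t:convex}
Let $\cM$ be the flow, without mass drop, starting at a smooth compact embedded $k$-convex hypersurface $M_0\subset\dR^{n+1}$, where $1\le k\le n$. Then
\[
\sup_{t\ge0}\int|A|^{n+1-k}\,dM_t\le\sup_{t\ge0}\int r_\cM^{-(n+1-k)}\,dM_t<\infty .
\]
\end{theorem}

In \cite{CHN} this is proved for all exponents below $n+1-k$. On the shrinking cylinder $\dR^{k-1}\times S^{n+1-k}$ the local integrals are unbounded for every larger exponent.

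\begin{remark}
Two questions remain open. We do not know whether the logarithm is needed for $j=n-1$. For $j\le n-2$ we show that $Q\ge1$, but we do not determine the best $Q$. Note also that the flow in Theorem \ref{t:example} is the sum of a flow out of a singular cone and some static planes. We make no claim that it arises from smooth embedded initial data.
\end{remark}

\subsection{Relationship with other works}

For flows with only cylindrical singularities, Colding and Minicozzi \cite{CM} proved rectifiability of the strata and finiteness of the measure of the singular set. Fang and Li \cite{FL} obtained \eqref{chn} with $\varepsilon=0$ for mean convex flows. Huang and Jiang \cite{HJ} obtained sharp estimates for the singular set of flows of embedded surfaces in $\dR^3$. These works use the uniqueness of cylindrical tangent flows. They are consistent with Theorem \ref{t:sharp}(c), since a shrinking cylinder is empty for $t>0$. Theorem \ref{t:convex} is due to Gianniotis and Haslhofer \cite{GH} for $k=2$, and it is remarked in \cite{HJ} that the method there also gives the case $k=n$.

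The decomposition by scales in Section \ref{ss:log} is a variant of the energy decomposition of \cite{CHN}. The use of $\beta$-numbers and the induction on the density in Section \ref{s:sharp} come from \cite{NV1}. Fu, Wang, Wu and Zhang \cite{FWWZ} carried out the Naber--Valtorta argument on time slices of the harmonic map flow, and noted that it should apply to mean curvature flow. Theorem \ref{t:sharp}(a) is a result of that kind. Koirala \cite{Ko} has announced a parabolic Reifenberg theorem for measures, with applications to geometric flows left for later. We do not use it, but the gain at a change between horizontal and vertical models (Lemma \ref{l:switch}) is also one of his key observations. Liu and Workman \cite{LW} proved parabolic rectifiability of the whole spacetime support of a Brakke flow.

Our example starts from two crossing planes. Ilmanen \cite{I2} discusses the non-selfsimilar evolutions of this cone, and asks what happens if the spacing of the holes that open along the axis is varied. We let the spacing vary geometrically.

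\section{Preliminaries}

A number is \emph{dyadic} if it is an integer power of $2$. Constants $C_N$ depend only on $N$. Other constants may depend on $\eta,\Lambda,n,N$ as well as on the parameters shown.

Suppose that each point $X$ of a bounded set has a dyadic radius $s_X\le\sigma$. Go through the radii in decreasing order, and at each stage choose a maximal separated set among the points of that radius not yet covered. This gives separated points $X_a$, with radii $s_a$, such that each $X$ lies in some $B_{s_a}(X_a)$ with $s_a\ge s_X$. We call this a \emph{Vitali selection}.

\subsection{Localized monotonicity formula and blowup limits}

Let $\cM\in\cB^n_\Lambda(B_2)$, and fix a dyadic $r_0\le(8n)^{-1/2}$. For $X=(x_0,t_0)\in\overline B_1$ put
\[
\phi_X=\frac{e^{-|x-x_0|^2/4(t_0-t)}}{(4\pi(t_0-t))^{n/2}},\qquad\psi_X=\big(1-4|x-x_0|^2-8n(t-t_0)\big)_+^3 ,
\]
and $\Theta(X,r)=\int\phi_X\psi_X\,dM_{t_0-r^2}$ for $r\le r_0$. The cutoff satisfies $\partial_t\psi_X-\operatorname{div}_M\nabla\psi_X\le0$. By the localized form of Huisken's formula \cite{Hu,Ec}, $\Theta(X,r)$ is nondecreasing in $r$. It is bounded by a constant $\Lambda'$, and so are the area ratios in $B_{7/4}$. For a flow $\cN$ on all of $\dR^N$, $\Theta_\cN$ denotes the Gaussian ratio without cutoff.

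By the compactness theorem \cite{I1}, blowup limits exist along subsequences, with convergence of the measures at every time. The supports converge as well. So do the Gaussian ratios, even with moving centers, provided the limit is continuous at the time in question. We write $\cN(f)=\iint f\,d\cN_t\,dt$. For $g\geq0$, the function $t\mapsto\int g\,d\cN_t$ is nonincreasing up to a Lipschitz term. Hence the properties of being selfsimilar or static, and the space $V(\cN)$, depend only on this spacetime measure.

\begin{lemma}\label{l:limit}
Let $\cM^\alpha_{X_\alpha,s_\alpha}\to\cN$ be a blowup limit. Suppose that $Y_\alpha$ lies in the closure of $\cS^j_{\eta,r_\alpha}(\cM^\alpha)$, that $r_\alpha/s_\alpha\to0$, and that the rescaled points $Y_\alpha$ converge to $Y$. Then $Y\in\cS^j(\cN)$.
\end{lemma}

\begin{proof}
After moving $Y_\alpha$ by $o(s_\alpha)$, we may assume that it lies in the stratum. As a spacetime measure, any tangent flow of $\cN$ at $Y$ is a limit of flows $\cM^\alpha_{Y_\alpha,\lambda_\alpha s_\alpha}$ with $\lambda_\alpha\to0$ so slowly that $\lambda_\alpha s_\alpha\ge r_\alpha$. A subsequence converges at all times, hence in $d_\cB$. So the limit is not $(j+1)$-selfsimilar.
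\end{proof}

This is the only property of the strata used for the upper bounds. In Sections \ref{s:vol}--\ref{s:rect} we therefore replace each $\cS^j_{\eta,r}$ by its closure.

\subsection{A Euclidean packing lemma}

For a measure $\mu$ on $\dR^N$ and $1\le k<N$, let
\[
\beta(x,s)^2=\inf_P\,s^{-k-2}\int_{B_s(x)}\dist(y,P)^2\,d\mu(y),
\]
where $P$ ranges over affine $k$-planes. We use two known results.

The first is the discrete Reifenberg theorem of \cite[Theorem 3.4]{NV1}, in the form of \cite[Theorem 1.1]{Mi}. Let $\mu=\sum r_a^k\delta_{x_a}$, where the balls $B_{r_a}(x_a)\subset B_2$ are disjoint. If
\[
\int_{B_r(x)}\int_0^r\beta(y,s)^2\,\frac{ds}s\,d\mu(y)\le r^k\quad\text{for all }B_r(x)\subset B_2,
\]
then $\mu(B_1)\le C_N$.

The second is \cite[Theorem 1.1]{AT}. A finite measure is $k$-rectifiable if, at almost every point, its upper $k$-density is positive and finite and $\int_0^1\beta^2\,ds/s<\infty$.

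\begin{lemma}\label{l:euclid}
There is $\delta_0=\delta_0(N)>0$ with the following property. Let $0\le k\le N$ and let $\sigma$ be dyadic. Let $x_a\in\dR^N$ be finitely many separated points, with radii $r_a\le\sigma$ and mutual distances less than $\sigma$. Suppose that for dyadic $s\in(r_a,\sigma]$ there are $k$-dimensional subspaces $V_a(s)$ and numbers $w_a(s)\ge0$ such that $\sum_sw_a(s)\le\delta_0$ and
\begin{equation}\label{e:hyp}
\dist(x_b-x_a,V_a(s))^2\le s^2\big(w_a(s)+w_b(s)\big)\quad\text{if }0<|x_a-x_b|<s\le\sigma .
\end{equation}
Then $\sum r_a^k\le C_N\sigma^k$.
\end{lemma}

\begin{proof}
For $k=0$, \eqref{e:hyp} allows only one point. For $k=N$, compare volumes. Let $0<k<N$, and assume that there are at least two points. For $s>\sigma$ put $V_a(s)=V_a(\sigma)$ and $w_a(s)=(\sigma/s)^2w_a(\sigma)$. Then \eqref{e:hyp} holds at all scales, and $\sum_sw_a(s)\le2\delta_0$. Let $\mu=\sum r_a^k\delta_{x_a}$ and
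\[
\Gamma=\sup_{x,s}\ s^{-k}\sum\{r_a^k:\ x_a\in B_s(x),\ r_a\le s\}.
\]
For dyadic $s$,
\begin{equation}\label{e:beta}
\beta(x_a,s)^2\le s^{-k}\sum_{0<|x_b-x_a|<s}r_b^k\big(w_a(s)+w_b(s)\big),
\end{equation}
and every term of this sum has $r_a,r_b<s$. Hence, for $s\le2r$,
\[
\int_{B_r(x)}\beta(y,s)^2\,d\mu(y)\le2\Gamma\sum\{r_a^kw_a(s):\ x_a\in B_{3r}(x),\ r_a<s\}.
\]
Summing over $s$ gives $\int_{B_r(x)}\int_0^r\beta^2\,\frac{ds}s\,d\mu\le C_N\delta_0\Gamma^2r^k$. Apply the discrete Reifenberg theorem, after rescaling, to the disjoint balls $B_{r_a/2}(x_a)$ counted in $B_s(x)$. We obtain $\Gamma\le C_0(N)$, provided $\delta_0\Gamma^2\le c(N)$.

Choose $\delta_0=c(N)/(C_0+1)^2$, decreased if necessary for the case $k=0$. Adding one point increases $\Gamma$ by at most $1$. So $\Gamma\le C_0$ follows by induction on the number of points.
\end{proof}

\section{Volume estimates for quantitative strata}\label{s:vol}

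In this section we prove Theorem \ref{t:log}. The main step is a packing estimate for points whose density is almost constant over a range of scales.

\subsection{Cone-splitting with a linear error}

Let $\cL=x\cdot\nabla+2t\partial_t+n+2$. A nonzero flow $\cN$ is selfsimilar if and only if $\cN(\cL f)=0$ for all $f\in C_c^\infty(\{t<0\})$. For dyadic $R\ge2$ and $2Rs\le r_0$, put
\[
W_R(X,s)=\Theta(X,2Rs)-\Theta\big(X,\tfrac s{2R}\big),\qquad\Omega_R=\{|x|<R,\ -R^2<t<-R^{-2}\}.
\]

\begin{lemma}\label{l:linear}
For $f\in C_c^\infty(\Omega_R)$ we have $|\cM_{X,s}(\cL f)|\le C(R)\|f\|_{C^1}W_R(X,s)^{1/2}$.
\end{lemma}

\begin{proof}
Rescale so that $X=0$ and $s=1$. Write $\phi$ for the heat kernel, $\psi$ for the rescaled cutoff, and $W=W_R(X,s)$. Then $\psi\ge1/2$ on $\Omega_R$. Put $S=H-\nabla^\perp\log\phi$.

Let $g\ge0$ have compact support in $\{t<0\}$. Test \eqref{brakke} with $g\phi$, and add the first variation identity for the field $g\nabla\phi$. Huisken's computation gives
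\[
\nu(g):=\cM\Big(\phi\big[\partial_tg+\nabla g\cdot\nabla\log\phi+\nabla g\cdot S-g|S|^2\big]\Big)\ge0 .
\]
Thus $\nu$ is a nonnegative measure. Take $g=\zeta(t)\psi$, where $\zeta$ rises from $0$ to $1$ on $(-4R^2,-R^2)$ and falls back to $0$ on $(-R^{-2},-R^{-2}/4)$. The first variation identity for $\phi\nabla\psi$ gives
\[
\nu(\zeta\psi)+\cM(\zeta\psi\phi|S|^2)=\cM(\zeta'\psi\phi)+\cM\big(\zeta\phi(\partial_t\psi-\operatorname{div}_M\nabla\psi)\big)\le W .
\]
So for any $g\in C_c^\infty(\Omega_R)$, of either sign, the Cauchy--Schwarz inequality and $W\le\Lambda'$ yield
\[
\big|\cM\big(\phi[\partial_tg+\nabla g\cdot\nabla\log\phi]\big)\big|\le C(R)\|g\|_{C^1}W^{1/2}.
\]
Now take $g=2tf/\phi$. Since $\nabla\log\phi=x/2t$ and $t/\phi$ is parabolically homogeneous of degree $n+2$, the integrand on the left is $\cL f$.
\end{proof}

Let $\cL'$ be the operator $\cL$ centered at $(v,\tau)$. Then $K:=\cL-\cL'=v\cdot\nabla+2\tau\partial_t$ and $[K,\cL]=v\cdot\nabla+4\tau\partial_t$. Hence
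\begin{equation}\label{e:comm}
v\cdot\nabla f=(\cL-\cL')(2f-\cL f)+\cL(Kf).
\end{equation}
Suppose that $Y\in B_s(X)$ has position $(v,\tau)$ in $\cM_{X,s}$, and that $f\in C_c^\infty(\Omega_R\cap\{t<-2\})$. Applying Lemma \ref{l:linear} at $X$ and at $Y$, we obtain
\begin{equation}\label{e:split}
\cM_{X,s}(v\cdot\nabla f)^2\le C(R)\|f\|_{C^2}^2\big(W_{2R}(X,s)+W_{2R}(Y,s)\big).
\end{equation}

We call $Y$ a \emph{center} of $\cN$ if $\cN-Y$ is selfsimilar. The following qualitative facts go back to \cite{W1,CHN}.

\begin{lemma}\label{l:cone}
Let $\cN$ be a selfsimilar blowup limit.
\begin{enumerate}
\item[(a)] If $(v,\tau)$ is a center, then $v\in V(\cN)$. If also $\tau\ne0$, then $\cN_t$ is a fixed cone for $t<\max(0,\tau)$. In that case the tangent flow at the earlier of the two centers is static, with $d\ge d(\cN)$.
\item[(b)] Let $\cN'$ be a tangent flow at $(z,t)\in\cN$, where $t\le0$. Then $V(\cN')\supset V(\cN)$. If $t<0$, then $\cN'$ is static. If $t=0$, or if $\cN_{-1}$ is a cone, then $z\in V(\cN')$.
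\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $f$ supported in $\{t<\min(0,\tau)\}$, \eqref{e:comm} gives $\cN(v\cdot\nabla f)=0$, and then $\cN(Kf)=0$ gives $\tau\cN(\partial_tf)=0$. Selfsimilarity about the later center extends this up to time $\max(0,\tau)$.

(b) Rescale the identity $\cN(\cL f)=0$ about $(z,t)$ and keep the leading term. This term is $2t\partial_t$ if $t<0$. It is $z\cdot\nabla$ if $t=0$, or if $\cN$ does not depend on time in $\{t<0\}$.
\end{proof}

\subsection{Horizontal and vertical scales}

A point $X$ is \emph{$(\delta,s)$-pinched} if
\[
s\le\delta r_0,\qquad X\in\cS^j_{\eta,\delta s},\qquad\Theta(X,s/\delta)-\Theta(X,\delta s)\le\delta .
\]
By Lemmas \ref{l:limit} and \ref{l:linear}, a limit of $(\delta_\alpha,s_\alpha)$-pinched points with $\delta_\alpha\to0$ is a center of the blowup limit $\cN$ at the scales $s_\alpha$, and lies in $\cS^j(\cN)$.

Fix a dense sequence $f_1,f_2,\ldots$ in $C_c^\infty(\{t<-2\})$. For $m\ge1$ and small $s$, consider the quadratic form
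\[
Q^m_{X,s}(v)=\sum_{l\le m}\cM_{X,s}(v\cdot\nabla f_l)^2\qquad(v\in\dR^N).
\]
Denote its eigenvalues by $q_1\le\dots\le q_N$, and put $q_k=0$ for $k\le0$ and $q_{N+1}=\infty$. Suppose that $q_{k+1}\ge1/m$, and let $V(X,s)$ be the span of the first $k$ eigenvectors. Then \eqref{e:split} gives, for $X=(x,t)$ and $Y=(y,t')\in B_s(X)$,
\begin{equation}\label{e:plane}
\dist(y-x,V(X,s))^2\le s^2\big(w(X,s)+w(Y,s)\big),\qquad w:=C(m)\,W_{R(m)} .
\end{equation}

\begin{lemma}\label{l:types}
For every $\rho\in(0,1/4]$ there are $m=m(\rho)$ and $\delta=\delta(\rho)$ such that every $(\delta,s)$-pinched point $X=(x,t)$ has the following properties:
\begin{enumerate}
\item[(a)] $q_{j+1}\ge1/m$;
\item[(b)] if $q_{j-1}<1/m$, then every $(\delta,s)$-pinched point $(y,t')\in B_s(X)$ satisfies $|t'-t|\le\rho^2s^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $m_\alpha\to\infty$ and with $\delta_\alpha\to0$ fast enough for the forms to be defined. Pass to a selfsimilar limit $\cN$ with $0\in\cS^j(\cN)$. If $q_k<1/m_\alpha$ along the sequence, then $d(\cN)\ge k$. For $k=j+1$ this contradicts $0\in\cS^j(\cN)$, which proves (a).

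If (b) fails, then $d(\cN)\ge j-1$ and there is a second center in $\cS^j(\cN)$ at a different time. By Lemma \ref{l:cone}(a), the earlier center has a $(j+1)$-selfsimilar tangent flow. This is a contradiction.
\end{proof}

A pinched point is \emph{vertical} at scale $s$ if $q_{j-1}\ge1/m$, and \emph{horizontal} otherwise. This is its \emph{type}, which depends on $\rho$. Only the horizontal type occurs for $j\le1$. Estimate \eqref{e:plane} holds with $k=j$ for horizontal points, and with $k=j-2$ for vertical points.

From now on $\rho$ and $\delta=\delta(\rho)$ are dyadic. We decrease $\delta$ so that, for $r\le\sigma\le\delta r_0$,
\begin{equation}\label{e:sum}
\Theta(X,\sigma/\delta)-\Theta(X,\delta r)\le\delta\quad\Longrightarrow\quad\sum_{s\in[r,\sigma]\text{ dyadic}}w(X,s)\le\min(\delta_0,\rho^2).
\end{equation}
This is possible because the sum telescopes with overlap bounded in terms of $m$.

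\begin{lemma}\label{l:switch}
Suppose that $X$ is pinched at the scales $s$ and $2s$, with different types. Then the points of $B_s(X)$ that are pinched at both scales can be split into $C_N\rho^{2-j}$ sets of diameter less than $\rho s$.
\end{lemma}

\begin{proof}
At the vertical scale, \eqref{e:plane} and \eqref{e:sum} place these points within $4\rho s$ of a $(j-2)$-dimensional plane in space. At the horizontal scale, Lemma \ref{l:types}(b) confines them to a time interval of length $8\rho^2s^2$.
\end{proof}

\subsection{Packing of pinched points}

Let $\sigma\le\delta r_0$ be dyadic. A \emph{$\delta$-pinched family at scale $\sigma$} is a finite set $F$ with $\diam F<\sigma$ and with radii $r_X\le\sigma$, such that
\[
X\in\cS^j_{\eta,\delta r_X},\qquad\Theta(X,\sigma/\delta)-\Theta(X,\delta r_X)\le\delta\qquad(X\in F).
\]
Each $X\in F$ is then $(\delta,s)$-pinched for all $s\in[r_X,\sigma]$. We write $\fm(F)=\sum_{X\in F}r_X^j$.

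\begin{lemma}\label{l:onetype}
Let $F$ be a separated $\delta(\rho)$-pinched family at scale $\sigma$. Suppose that all $X\in F$ have one and the same type at all dyadic scales in $(r_X,\sigma]$. Then $\fm(F)\le C_N\sigma^j$.
\end{lemma}

\begin{proof}
Suppose that the type is horizontal. For distinct $X,Y\in F$, let $s$ be the smallest dyadic number greater than $d(X,Y)$. By Lemma \ref{l:types}(b), their times differ by at most $\rho^2s^2<d(X,Y)^2$. So the projection to $\dR^N$ is an isometry on $F$. By \eqref{e:plane} and \eqref{e:sum}, Lemma \ref{l:euclid} applies with $k=j$.

Suppose that the type is vertical. For $t\in\dR$ let $F_t=\{X\in F:|t_X-t|<r_X^2/2\}$, where $t_X$ is the time of $X$. The times of distinct $X,Y\in F_t$ differ by less than $\max(r_X,r_Y)^2\le d(X,Y)^2$. So the projection is an isometry on $F_t$, and Lemma \ref{l:euclid} gives $\sum_{F_t}r_X^{j-2}\le C_N\sigma^{j-2}$. Now integrate in $t$, noting that $F_t$ is empty outside an interval of length $2\sigma^2$.
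\end{proof}

The next lemma deals with changes of type. A family is \emph{$\gamma$-separated} if it is separated with respect to the radii $\gamma r_X$.

\begin{lemma}\label{l:remove}
There is $\rho_0=\rho_0(N)$ such that the following holds for $\rho\le\rho_0$. Let $F$ be a $\gamma$-separated $\delta(\rho)$-pinched family at scale $\sigma$. Suppose that $\fm(G)\le Bs^j$ whenever $G\subset F$ is a pinched family at a scale $s\le\sigma$ whose points have one and the same type at all dyadic scales in $[r_X,s]$. Then $\fm(F)\le(4B+C)\sigma^j$, where $C$ depends only on $N,\rho,\gamma$.
\end{lemma}

\begin{proof}
Let $K$ be the supremum of $s^{-j}\fm(G)$ over dyadic $s\le\sigma$ and over $G\subset F$ with $\diam G<s$ and radii at most $s$. It is finite, since $F$ is finite. Fix such $G$ and $s$. At the cost of a factor $2$, assume that all points of $G$ have the same type at scale $s$.

The points that keep this type at all dyadic scales in $[r_X,s]$ contribute at most $Bs^j$. For any other $X$, let $s_X\ge r_X$ be the largest dyadic scale below $s$ at which the type is different. Make a Vitali selection with the radii $s_X$. By Lemma \ref{l:onetype}, $\sum s_a^j\le C_Ns^j$.

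The points assigned to $B_{s_a}(X_a)$ have $r_X\le s_a$. At most $C(N,\rho,\gamma)$ of them have $r_X>\rho s_a$. By Lemma \ref{l:switch}, the others contribute at most $C_N\rho^{2-j}K(\rho s_a)^j$. Therefore
\[
K\le2B+C_N\rho^2K+C(N,\rho,\gamma).
\]
Choose $\rho_0$ with $C_N\rho_0^2\le1/2$.
\end{proof}

Put $\delta_1=\delta(\rho_0)$. Lemmas \ref{l:onetype} and \ref{l:remove} together give the packing estimate.

\begin{proposition}\label{p:pack}
Every separated $\delta_1$-pinched family at scale $\sigma$ satisfies $\fm(F)\le C_1\sigma^j$, where $C_1=C_1(N)$.
\end{proposition}

\subsection{Conclusion of the argument}\label{ss:log}

\begin{proof}[Proof of Theorem \ref{t:log}]
We may assume $r<r_0$. Label each $X\in\cS^j_{\eta,r}$ by the function $s\mapsto\lfloor\Theta(X,s)/\delta_1\rfloor$ on the dyadic scales in $[r,r_0]$. This function is monotone, with values in $\{0,\dots,Q\}$, where $Q=\lfloor\Lambda'/\delta_1\rfloor$. So there are at most $C(1+|\log r|)^Q$ labels. Let $F$ be the set of points with a given label. It suffices to cover $F$ by $Cr^{-j}$ balls of radius $r$.

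The scales fall into at most $Q+1$ blocks $[a,b]$ on which the label is constant. We claim that the part of $F$ in any ball of radius $b$ is covered by $C(b/a)^j$ balls of radius $a/2$. This is clear if $b/a<\delta_1^{-2}$. Otherwise, split this part into $C$ pieces of diameter less than $\delta_1b$. In each piece, a maximal separated subset with all radii equal to $a/\delta_1$ is a $\delta_1$-pinched family at scale $\delta_1b$. By Proposition \ref{p:pack} it has at most $C_1(b/a)^j$ points, and the claim follows.

Applying the claim to the blocks in turn, we cover $F$ by $C^{Q+2}r^{-j}$ balls of radius $r$.
\end{proof}

\section{Estimates without logarithmic loss}\label{s:sharp}

In this section we prove Theorem \ref{t:sharp}, assuming throughout that one of the cases (a), (b), (c) holds. Fix a dyadic $\rho\le\rho_0$, to be chosen depending only on $N$, and put $\varepsilon=\min(\delta(\rho),\delta_1)$. Types refer to this $\rho$.

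For $j=n$ we also use the dissipation measure $\cD(g)=\cM(\partial_tg+\nabla g\cdot H)$. By \eqref{brakke}, $\cD(g)\ge\cM(g|H|^2)$ for $g\ge0$. Since $\cD(g)=\cM(\partial_tg-\operatorname{div}_M\nabla g)$, the area ratio bound gives
\begin{equation}\label{e:diss}
\cD(B_{2\sigma}(X))\le C\sigma^n\qquad(X\in\overline B_1,\ \sigma\le r_0/4).
\end{equation}

\subsection{Position of a point relative to the pinched set}

\begin{lemma}\label{l:line}
There is a dyadic $\delta\le\min(\varepsilon/2,\rho)$ with the following property. Let $\cM\in\fF$, $s\le\delta r_0$ and $X\in\cS^j_{\eta,\delta s}$, and suppose that $\Theta(X,\varepsilon s/2)<E-\varepsilon$. Let $P\subset B_s(X)\cap\cS^j_{\eta,\delta s}$ be a finite set, lying in the time slice of $X$ in case (a), such that
\[
E-\delta\le\Theta(Y,\delta s)\le\Theta(Y,s/\delta)\le E\qquad(Y\in P).
\]
Then one of the following holds:
\begin{enumerate}
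\item[(i)] $P$ can be split into $C_N\rho^{1-j}$ sets of diameter less than $\rho s$;
\item[(ii)] $P\cap B_{\delta s}(X)=\emptyset$, no point of $P$ is later than $t_X+s^2/8$, and some $Y\in P$ has $|t_Y-t_X|>\rho^2s^2$;
\item[(iii)] $j=n$, and for some dyadic $\lambda\in[\delta,1]$ we have $P\cap B_{\lambda s}(X)=\emptyset$ and $\cD(B_{\lambda s/2}(X))\ge\delta s^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_\alpha\to0$, and rescale so that $X=0$ and $s=1$. Along a subsequence, the flows converge to $\cN$, the levels converge to $E$, and the nonempty sets $P_\alpha$ converge to a compact set $P$. The origin and the points of $P$ lie in $\cS^j(\cN)$. Every $Y\in P$ is a center with $\Theta_\cN(Y,\cdot)\equiv E$, whereas $\Theta_\cN(0,\varepsilon/2)\le E-\varepsilon$. In particular $0\notin P$.

Let $(y,T)$ be a latest point of $P$. Put $V=V(\cN-(y,T))$ and $d=\dim V$, so that $d\le j$. By Lemma \ref{l:cone}(a), $P\subset(y+V)\times\dR$. Moreover, if $P$ meets two time slices, then $d\le j-2$ and $\cN$ is a fixed cone before time $T$.

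Alternative (i) holds for large $\alpha$ if $P$ lies in one time slice and $d\le j-1$. It also holds if $d\le j-3$, or if $d=j-2$ and $P\subset\{|t|\le\rho^2\}$. Two cases remain.

\emph{Case 1: $d=j-2$, and $P$ meets two time slices and has a point with $|t|>\rho^2$.} Suppose that $T>0$. Then $0\notin y+V$, since otherwise $\Theta_\cN(0,\cdot)\equiv E$. By Lemma \ref{l:cone}(b), the tangent flows at $0$ are static with at least $j-1$ spatial symmetries. This contradicts $0\in\cS^j(\cN)$. So $T\le0$, and (ii) holds for large $\alpha$.

\emph{Case 2: $d=j$ and $P\subset\{t=T\}$.} If $T>0$, the tangent flows at $0$ are static with at least $j$ spatial symmetries. If $T=0$, then $0\notin y+V$ as before, and they have at least $j+1$ spatial symmetries. Both are impossible, so $T<0$.

This cannot happen in case (a). It cannot happen in case (c), because $\cN-(y,T)$ is a selfsimilar blowup limit with a point of its $j$-th stratum at a positive time. Since $d\le n$, we are left with $j=n$.

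Then $\cN_t$ is a multiple of the plane $y+V$ for $t<T$. By comparison with spheres, $\cN$ stays in this plane at all times. Choose a dyadic $\lambda\le1$ with $P\cap\overline B_\lambda=\emptyset$. As (iii) fails, $\cD^\alpha(B_{\lambda/2})\to0$, and so $\iint|H|^2\to0$ in $B_{\lambda/2}$ as well. Hence $\cN(\partial_tg)=0$ for $g$ supported in $B_{\lambda/2}$. The tangent flow at $0$ is therefore static, and by the constancy theorem it is a multiple of the plane. This contradicts $0\in\cS^n(\cN)$.
\end{proof}

\subsection{Induction on the density}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
We may assume that the given points form a finite set $F$, that the radii $r_X$ are dyadic, and that $X\in\cS^j_{\eta,\delta r_X}$. Here $\delta$ is from Lemma \ref{l:line}, and $\kappa=\delta/2$. Let $K(E)$ be the supremum of $\sigma^{-j}\fm(G)$ over dyadic $\sigma\le\delta r_0$ and sets $G\subset F$ such that
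\[
\diam G<\sigma,\qquad r_X\le\sigma\ \text{ and }\ \Theta(X,\sigma/\delta)\le E\quad(X\in G).
\]
Then $K(E)$ is finite, and it vanishes for $E<0$. We will show that
\begin{equation}\label{e:rec}
K(E)\le C_NC_1\rho\,K(E)+C(\delta)\big(1+K(E-\delta)\big).
\end{equation}
With $C_NC_1\rho\le1/2$, iteration gives $K(\Lambda')\le C$. The theorem follows, since $\overline B_1$ splits into boundedly many sets of diameter less than $\delta r_0$, and boundedly many points have $r_X>\delta r_0$.

Fix $G$ and $\sigma$ as above. Suppose that $G'\subset G$ lies in a ball of dyadic radius $s\le\sigma$, and that $r_Y\le s$ and $\Theta(Y,\delta s)<E-\delta$ on $G'$. Then
\begin{equation}\label{e:drop}
\fm(G')\le C(\delta)\big(1+K(E-\delta)\big)s^j .
\end{equation}
Indeed, at most $C(\delta)$ points have $r_Y>\delta^2s$, and the others split into $C(\delta)$ sets of diameter less than $\delta^2s$.

For $X\in G$, let $s_X$ be the smallest dyadic $s\in[r_X,\sigma]$ with $\Theta(X,\varepsilon s)\ge E-\varepsilon$. The points for which there is no such scale are controlled by \eqref{e:drop} with $s=\sigma$. The others, with the radii $s_X$, form an $\varepsilon$-pinched family at scale $\sigma$. By Proposition \ref{p:pack}, those with $s_X=r_X$ contribute at most $C_1\sigma^j$.

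Now let $s_X>r_X$. All $Y\in G\cap B_{s_X}(X)$ have $r_Y\le s_X$. So Lemma \ref{l:line} applies with $s=s_X$ and
\[
P_X=\{Y\in G\cap B_{s_X}(X):\ \Theta(Y,\delta s_X)\ge E-\delta\}.
\]
We treat the points in each of the three alternatives separately.

\emph{Alternative (i).} Make a Vitali selection with the radii $s_X$. By Proposition \ref{p:pack}, $\sum s_a^j\le C_1\sigma^j$. In $B_{s_a}(X_a)$, the points outside $P_{X_a}$ are controlled by \eqref{e:drop}. At most $C(\rho)$ points of $P_{X_a}$ have radius greater than $\rho s_a$. The rest contribute at most $C_N\rho^{1-j}K(E)(\rho s_a)^j$. The total is bounded by $\sigma^j$ times the right side of \eqref{e:rec}.

\emph{Alternatives (ii) and (iii).} Make a Vitali selection with the radii $\delta s_X$ or $\lambda s_X$, respectively, and write $s_a=s_{X_a}$. The selected ball about $X_a$ misses $P_{X_a}$, so \eqref{e:drop} applies to it with $s=s_a$. It remains to prove that $\sum s_a^j\le C(\delta)\sigma^j$.

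In (iii), the balls of half the selected radii are disjoint, and the bound follows from \eqref{e:diss}.

In (ii), each $X_a$ is vertical at scale $s_a$, by Lemma \ref{l:types}(b). The $X_a$, with the radii $s_a$, form a $\delta$-separated $\varepsilon$-pinched family. By Lemma \ref{l:remove}, it is enough to bound a subfamily at a scale $s\le\sigma$ in which each $X_a=(x_a,t_a)$ is vertical at all dyadic scales in $[s_a,s]$. For $t\in\dR$ let
\[
I_t=\{a:\ s_a^2/4<t-t_a<s_a^2/2\}.
\]
If $a,b\in I_t$ and $|x_a-x_b|<s_a/2$, then $s_b\ge s_a/2$. For suppose that $s_b\le s_a/4$. Any point of the nonempty set $P_{X_b}$ then belongs to $P_{X_a}$, and its time exceeds
\[
t_a+s_a^2/4-3s_b^2/2>t_a+s_a^2/8 .
\]
This contradicts (ii).

Now make a Vitali selection among the points $x_a\in\dR^N$, $a\in I_t$, with the radii $s_a/2$. By what we just showed, and by $\delta$-separation, each selected index accounts for at most $C(\delta)$ indices. Lemma \ref{l:euclid} applies to the selected points with $k=j-2$, since the times of any two of them differ by less than $\max(s_a,s_b)^2/2$. Hence $\sum_{I_t}s_a^{j-2}\le C(\delta)s^{j-2}$. Integrating in $t$ gives $\sum s_a^j\le C(\delta)s^j$, and \eqref{e:rec} follows.

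For the last statement of the theorem, take a maximal separated subset of $\cS^j_{\eta,r}$ with all radii equal to $r/\kappa$.
\end{proof}

\section{Rectifiability of the strata}\label{s:rect}

\begin{proof}[Proof of Theorem \ref{t:rect}]
Write $\Theta(X)=\lim_{s\to0}\Theta(X,s)$. Each $\cS^j_\eta$ is a countable union of Borel sets $F$ such that, for some dyadic $\sigma$, we have $\diam F<\sigma$ and $\Theta(X,\sigma/\delta_1)-\Theta(X)\le\delta_1$ on $F$. By Proposition \ref{p:pack}, $\cH^j(F)<\infty$. By Egorov's theorem, it suffices to treat compact sets $F$ of this kind on which $\Theta(\cdot,s)\to\Theta$ uniformly.

For any $\delta$, all points of $F$ are then $(\delta,s)$-pinched for all small $s$. In particular, if $\cN$ is a tangent flow at $X\in F$, then every limit of rescaled points of $F$ is a center of $\cN$ and lies in $\cS^j(\cN)$.

\emph{Step 1: the type is eventually constant.} Let $Z$ be the set of $X\in F$ whose type changes at infinitely many dyadic scales for every $\rho$. Fix $\rho$. For each $X\in Z$ choose a small scale $s_X$ at which the type changes, and make a Vitali selection. By Proposition \ref{p:pack}, $\sum s_a^j\le C_1\sigma^j$. By Lemma \ref{l:switch}, the $j$-dimensional Hausdorff content of $Z$ is at most $C_NC_1\rho^2\sigma^j$. Since $\rho$ is arbitrary, $\cH^j(Z)=0$.

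After a further countable decomposition, we may therefore assume the following for some $\rho$. All points of $F$ have one and the same type at all dyadic scales $s\le\sigma$, and $\Theta(X,\sigma/\delta(\rho))-\Theta(X)\le\delta(\rho)$ on $F$. Put $k=j$ in the horizontal case and $k=j-2$ in the vertical case. Since $q_{k+1}\ge1/m$, every tangent flow at a point of $F$ has $d(\cN)\le k$.

\emph{Step 2: at almost every $X\in F$, all tangent flows have the same space $V(\cN)$, and it has dimension $k$.} This is a Borel condition: it says that $V(X,s)$ converges to a space on which $Q^{m'}_{X,s}\to0$ for every $m'$. It is automatic if $k=0$. Let $k\ge1$, and let $F'$ be a compact set on which it fails. We must show that $\cH^j(F')=0$.

Let $G=F'$ in the horizontal case, and let $G$ be any time slice of $F'$ in the vertical case. The projection to $\dR^N$ is an isometry on $G$, and we identify $G$ with its image. By Lemma \ref{l:euclid}, the restriction $\mu$ of $\cH^k$ to $G$ satisfies $\mu(B_s(x))\le C_Ns^k$. As in \eqref{e:beta}, estimate \eqref{e:plane} gives
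\[
\int\beta(x,s)^2\,d\mu\le C_N\int w(X,s)\,d\mu ,
\]
and by \eqref{e:sum} the right side is summable over dyadic $s\le\sigma$. So $G$ is $k$-rectifiable by \cite{AT}; for $k=N$ this is trivial.

At $\mu$-almost every $X\in G$ there is an approximate tangent plane $V$, and each $v\in V$ is a limit of rescaled points of $G$. By Lemma \ref{l:cone}(a), $V\subset V(\cN)$ for every tangent flow $\cN$ at $X$, and hence $V=V(\cN)$. By the definition of $F'$, this forces $\cH^k(G)=0$. That settles the horizontal case.

In the vertical case, let $\{X_a\}$ be a maximal separated subset of $F'$ with all radii equal to $r$. Let $n_r(t)$ be the number of $a$ with $|t_a-t|<r^2/2$. Then
\[
r^j\,\#\{X_a\}=\int r^kn_r(t)\,dt .
\]
By Lemma \ref{l:euclid}, the points counted by $n_r(t)$ that lie over a spatial ball of radius $s\ge r$ number at most $C_N(s/r)^k$. In particular the integrand is bounded. Cover the $\cH^k$-null slice of $F'$ at time $t$ by finitely many open balls with $\sum s_i^k$ as small as we like. By compactness, all points counted by $n_r(t)$ lie over these balls when $r$ is small. Thus $r^kn_r(t)\to0$ for every $t$. Dominated convergence gives $\cH^j(F')=0$.

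\emph{Step 3: conclusion.} Let $X$ be a point as in Step 2, and let $V$ be the common space. Put $W_X=V\times\{0\}$ in the horizontal case and $W_X=V\times\dR$ in the vertical case. By Lemma \ref{l:cone}(a), all limits of rescaled points of $F$ lie in $W_X$. In the horizontal case this uses that they belong to $\cS^j(\cN)$. Hence
\[
\dist(Y-X,W_X)=o(d(X,Y))\qquad\text{as }Y\to X,\ Y\in F .
\]
Given $\ell>0$, sort the points $X$ by a nearby plane from a countable dense set, and by the scale below which the error is small. Then cut into pieces of small diameter. This covers almost all of $F$ by countably many $\ell$-Lipschitz graphs.

In the horizontal case the tangent flows are not static, so their spine is $W_X$. In the vertical case, each graph with $\ell<1$ projects onto a subset of its $j$-plane by a bi-Lipschitz map. Almost every point projects to a Lebesgue density point, with respect to parabolic balls. At such a point, every tangent flow has centers at arbitrarily late times. By Lemma \ref{l:cone}(a) it is static, and again its spine is $W_X$.
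\end{proof}

\section{A flow with logarithmic loss}

In this section we prove Theorem \ref{t:example}. We use coordinates $(x,y,z)$ on $\dR^3$, and the \emph{axis} is the $z$-axis. Let $\cC$ be the area measure of the two planes $\{|x|=|y|\}$. The crossing can be opened so as to join the two wedges $\{|x|>|y|\}$, or so as to join the other two. We alternate between these choices on dyadic intervals of the axis. The transitions between them must then merge at every scale, and this forces singularities.

\subsection{Two-sided flows}

A \emph{phase function} for an integral Brakke flow $\cA$ of surfaces in $\dR^3$ is a locally constant function $\chi$, with values $\pm1$, on the complement of the spacetime support. We require that, for almost every $t$, the reduced boundary of $\{\chi(\cdot,t)=1\}$ agrees up to a null set with the set where $\cA_t$ has odd multiplicity. We call $\chi$ \emph{monotone} if $\cA$ and $\chi$ are invariant under $x\mapsto-x$ and $y\mapsto-y$, and $\chi$ is nondecreasing in $|x|$ and nonincreasing in $|y|$.

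Both notions pass to limits of flows with bounded area ratios. Indeed, the supports converge, the limiting support is Lebesgue null, and the phase functions subconverge on each component of its complement. The parity condition persists by White's theorem \cite{W3}: if integral varifolds converge with locally bounded first variation, and the associated mod $2$ chains are cycles, then these chains converge to the chain of the limit.

A point is \emph{regular} if the flow is smooth with multiplicity one in a spacetime neighborhood of it. By Brakke's theorem \cite{Br,KT}, convergence of flows is smooth near a regular point of the limit.

\begin{lemma}\label{l:class}
Let $\cN$ be selfsimilar, with a monotone phase function and with $\Theta_\cN(0,1)<2$. Suppose that $\cN$ is static, or that $d(\cN)\ge2$, or that $V(\cN)$ contains the axis. Then $\cN$ is a static plane of multiplicity one.
\end{lemma}

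\begin{proof}
All densities of $\cN_{-1}$ are less than $2$. This varifold is either the cone over a stationary integral $1$-varifold in $S^2$, or the product of a line with an integral $1$-varifold in $\dR^2$ that is stationary for the Gaussian metric. By \cite{AA}, the $1$-varifold is a locally finite geodesic network. It has multiplicity one and at most triple junctions, and parity excludes these. So it is smooth and embedded. It is therefore a great circle in the first case, and a line or a circle in the second \cite{AL}.

The circle would make $\cN_{-1}$ a round cylinder about the axis. Then $\chi$ would change in the same way along the $x$- and $y$-directions, contrary to monotonicity. So $\cN_{-1}$ is a plane.

At positive times $\cN$ stays in this plane, with multiplicity $0$ or $1$. It cannot vanish, since the two phases would then be connected in the complement of the support.
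\end{proof}

\subsection{Persistence of an opening}

Let $\Phi_t(U)$ be the level set flow of an open set $U$, defined by uniformly continuous viscosity solutions \cite{ES,GGIS}. It is a semigroup, preserves inclusions, and agrees with smooth flows. By the stability of viscosity solutions, any compact subset of the spacetime track of $U$ lies in the track of $U\cap B_L$ for large $L$.

\begin{lemma}\label{l:persist}
There is $c>0$ with the following property. Suppose that $\varepsilon\le c\ell$, and that the open set $U$ contains $\{|y|<|x|-\varepsilon\}$ and $\{|y|<\varepsilon/4,\ |z|<\ell\}$. Then $\Phi_t(U)\supset B_{c\sqrt t}(0)$ for $0<t\le c\ell^2$.
\end{lemma}

\begin{proof}
Put $R(t)=(t+\varepsilon^2)^{1/2}$. Comparison with shrinking spheres gives
\begin{equation}\label{e:tail}
\Phi_t(U)\supset\{|y|<|x|-3R(t)\}.
\end{equation}
The curve shortening flow starting at the graph of $|x|$ is an expander, and lies above height $b\sqrt t$ for some $b>0$. Put $a=\min(1/4,b/2)$ and $G=\{|y|<\max(|x|-3,a)\}$. The boundary of $G$ consists of two entire graphs, which evolve smoothly and stay at distance at least $2a$. Hence
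\[
\Phi_t(G)\supset\{|y|<\max(a,b\sqrt t-3)\}.
\]
Fix $T>1$ with $b\sqrt{T-1}-3>a\sqrt T$. Choose $L$ so that the flow of $G\cap B_L$ contains the rectangle $\{|x|\le4\sqrt T,\ |y|\le a/2,\ z=0\}$ at all times $t\le T-1$, and the rectangle $\{|x|\le4\sqrt T,\ |y|\le a\sqrt T,\ z=0\}$ at time $T-1$.

Define $t_i$ by $R(t_i)=R_i:=T^{i/2}\varepsilon$, and put $\ell_0=\ell$ and $\ell_{i+1}=\ell_i-LR_i$. We claim that
\[
\Phi_{t_i}(U)\supset\{|y|<aR_i,\ |z|<\ell_i\}.
\]
This holds for $i=0$. If it holds for $i$, then by \eqref{e:tail} the set $\Phi_{t_i}(U)$ contains $R_iG\cap\{|z|<\ell_i\}$. Compare with translates of $R_i(G\cap B_L)$ along the axis. This gives the claim for $i+1$ where $|x|\le4R_{i+1}$, and \eqref{e:tail} gives it elsewhere.

The same comparison shows that, for $t_i\le t\le t_{i+1}$,
\[
\Phi_t(U)\supset\{|x|\le4R_i,\ |y|\le aR_i/2,\ |z|<\ell_{i+1}\}.
\]
Here $R_i\ge\sqrt{t/T}$ and $\ell_{i+1}\ge\ell-CR(t)$. The lemma follows for small $c$.
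\end{proof}

\subsection{Construction of the flow}

\begin{proposition}\label{p:flow}
There are $c>0$ and an integral Brakke flow $\cA$ in $\dR^{3,1}$ such that:
\begin{enumerate}
\item[(1)] $\cA_t=\cC$ for $t\le0$, and $\Theta_\cA\le2$;
\item[(2)] for $t>0$, the flow has a monotone phase function $\chi$;
\item[(3)] for $k\in\mathbb Z$ and $0<t<c4^{-k}$, the balls of radius $c\sqrt t$ about $(0,0,\pm2^{-k})$ miss the support at time $t$, and $\chi=(-1)^k$ on them.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $\varepsilon$ choose an even function $f_\varepsilon:\dR\to[-\frac12,\frac12]$ with Lipschitz constant $O(\varepsilon^{-1/2})$, such that
\[
f_\varepsilon(z)=\tfrac12(-1)^k\qquad\text{if }\big||z|-2^{-k}\big|\le2^{-k}/4\ \text{ and }\ 2^{-k}\ge\sqrt\varepsilon .
\]
Let $u$ solve the level set equation with initial datum $u_0=|x|-|y|+\varepsilon f_\varepsilon(z)$. By uniqueness, $u$ is even in $x$ and $y$. Comparing $u$ with its reflections in the planes $\{x=h\}$ and $\{y=h\}$ shows that it is nondecreasing in $|x|$ and nonincreasing in $|y|$.

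For $L\in\mathbb N$, let $u^L$ be the solution with initial datum $\min(u_0,L-|(x,y,z)|)$. Then $u^L\uparrow u$ locally uniformly. Choose $b$ with $|b|<\varepsilon/4$ such that all the sets $\{u^L=b\}$ are Lebesgue null. By Ilmanen's theorem on nonfattening flows of bounded sets \cite[11.4]{I1}, the reduced boundaries of $\{u^L(\cdot,t)>b\}$ form a Brakke flow of multiplicity one. By comparison with spheres, the sign of $u^L-b$ is almost everywhere constant on any spacetime ball that misses the support. So this sign defines a phase function.

The initial surfaces have uniformly bounded area ratios, and hence so do the flows. Let $L\to\infty$ along a subsequence. The phase function of the limit equals $1$ almost everywhere on $\{u>b\}$ and $-1$ almost everywhere else, so it is monotone. The support misses $\{u\ne b\}$.

Lemma \ref{l:persist} applies to $\{u_0>b\}$ about the points $(0,0,\pm2^{-k})$ with $k$ even, taking $\ell=2^{-k}/4$. With $x$ and $y$ exchanged, it applies to $\{u_0<b\}$ for $k$ odd. Now let $\varepsilon\to0$ along a subsequence. The limit flow satisfies (2) and (3), with a smaller $c$.

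The surfaces $\{u_0=b\}$ converge to $\cC$ as measures, because $\varepsilon f_\varepsilon'\to0$ uniformly. So the limit starts at $\cC$, and we extend it by $\cC$ to negative times. All Gaussian integrals of $\cC$ are at most $2$, and (1) follows from Huisken's formula.
\end{proof}

Let $\fA$ be the class of flows that satisfy (1), (2) and the following consequence of (3):
\begin{enumerate}
\item[(3$'$)] for every $t>0$, the measure at time $t$ vanishes on a ball of radius $c\sqrt t$ whose center lies on the axis, within distance $2\sqrt{t/c}$ of the origin.
\end{enumerate}
This class is compact and invariant under parabolic dilations. No member of it equals $\cC$ at a positive time.

\begin{lemma}\label{l:reg}
Let $\cA^\alpha\in\fA$, and let $X_\alpha=(0,0,z_\alpha,1)\in\cA^\alpha$ with $z_\alpha$ bounded. Suppose that $s_\alpha\to0$ and that $\cA^\alpha_{X_\alpha,s_\alpha}$ converges to a selfsimilar flow $\cN$. If $\cN$ is static, or $d(\cN)\ge2$, or $V(\cN)$ contains the axis, then $X_\alpha$ is regular for large $\alpha$.
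\end{lemma}

\begin{proof}
We claim that $\limsup\Theta_{\cA^\alpha}(X_\alpha,1/2)<2$. Otherwise some $\cA'\in\fA$ has $\Theta_{\cA'}(X,1/2)=2$ at a point $X=(0,0,z,1)$. By (1), $\Theta_{\cA'}(X,r)=2$ for all $r\ge1/2$. So $\cA'$ is selfsimilar about $X$ before time $3/4$. It therefore equals $\cC$ at these times, which is impossible.

Thus $\Theta_\cN(0,1)<2$. Now apply Lemma \ref{l:class} and Brakke's theorem.
\end{proof}

\begin{lemma}\label{l:sing}
There is $\vartheta>0$ such that, for every $k\in\mathbb Z$, the flow $\cA$ has a point $(0,0,z_k,t_k)$ that is not regular and satisfies
\[
|z_k|\le2^{-k},\qquad\vartheta4^{-k}\le t_k\le\tfrac c2\,4^{-k}.
\]
\end{lemma}

\begin{proof}
We first make two observations about any $\cA'\in\fA$ at positive times. By Lemma \ref{l:reg}, the points on the axis that are not regular lie in $\cS^1(\cA')$. This set has parabolic dimension at most $1$ by \cite{W1}. So for almost every $t>0$, all points of the support on the axis are regular.

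At a regular point on the axis, the tangent plane is invariant under both reflections. It is not $\{x=0\}$ or $\{y=0\}$, because $\chi$ is even and changes sign across the surface. So it is orthogonal to the axis.

Suppose that the lemma fails, and let $I$ be the segment $\{|z|\le1\}$ of the axis. Then there are $\vartheta_\alpha\to0$ and dyadic dilations $\cA^\alpha$ of $\cA$ whose points in $I\times[\vartheta_\alpha,c/2]$ are all regular. These flows satisfy (3), up to the sign of $\chi$. During this time interval they meet $I$ transversally and avoid its endpoints. So the number $n_\alpha$ of intersection points with $I$ does not depend on $t\in[\vartheta_\alpha,c/2]$. Evaluating at $t=\vartheta_\alpha$ and using the alternation in (3), we find that $n_\alpha\to\infty$.

Pass to a limit $\cA'\in\fA$, and choose $t\in(c/4,c/2)$ at which all its points on the axis are regular. At this time $\cA'$ meets $I$ transversally in finitely many points, and the convergence is smooth near them. Hence $n_\alpha$ is bounded, a contradiction.
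\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{t:example}]
Write $\dR^{n+1}=\dR^3\times\dR^{n-2-j}\times\dR^j\subset\dR^N$. Let $\cM$ be the sum of $\cA\times\dR^{n-2}$ and the $n+1-j$ static coordinate hyperplanes of $\dR^{n+1}$ that contain $\dR^j$. We claim that, for some $\eta>0$, the discs
\[
\Delta_k=\{((0,0,z_k),0,w,t_k):\ w\in\dR^j,\ |w|\le1/2\}\qquad(k\ge2)
\]
all lie in $\cS^j_\eta(\cM)$. This proves the theorem. Indeed, along a suitable arithmetic progression of indices, each $t_k$ is at most half of the previous one. The corresponding discs are then disjoint, and at least $c|\log r|$ of them have disjoint $r$-neighborhoods.

Suppose that the claim fails. Then there are points $X_\alpha\in\Delta_{k_\alpha}$, scales $s_\alpha\le1$ and $(j+1)$-selfsimilar flows $\cN^\alpha$ with $d_\cB(\cM_{X_\alpha,s_\alpha},\cN^\alpha)\to0$. Write $t_\alpha$ for the time of $X_\alpha$, and pass to a limit $\cM'$ of $\cM_{X_\alpha,s_\alpha}$.

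At a dense set of times, $\cM'$ is the limit of $\cN^\alpha$ in the unit ball. So in $B_1\cap\{t<0\}$ it is invariant under dilations. Moreover, either it is invariant there under $j+1$ independent translations, or it is invariant under $j-1$ of them and does not depend on time in $B_1$. Hence its tangent flows at the origin are $(j+1)$-selfsimilar. Replace $s_\alpha$ by $\lambda_\alpha s_\alpha$, with $\lambda_\alpha\to0$ slowly, and pass to a subsequence. We may then assume that
\[
\cM_{X_\alpha,s_\alpha}\to\cN,\qquad\cN\text{ is $(j+1)$-selfsimilar},\qquad s_\alpha^2/t_\alpha\to\infty\text{ or }0 .
\]
Since $\cN$ has locally finite mass, any static $n$-plane that is part of it passes through the origin and contains $V(\cN)$.

Suppose that $s_\alpha^2/t_\alpha\to\infty$. Then $|z_{k_\alpha}|/s_\alpha\to0$, so all the hyperplanes survive in the limit and $V(\cN)\subset\dR^j$. Therefore $\cN$ is static. But the rescalings of $\cA$ converge to a flow that equals $\cC$ at negative times and, by (3$'$), differs from $\cC$ at time $1$. This is a contradiction.

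Suppose that $s_\alpha^2/t_\alpha\to0$. Then all the hyperplanes survive except possibly $\{z=0\}$. So $V(\cN)$ is contained in the product of the axis and $\dR^j$. Either $V(\cN)$ equals this product, or $\cN$ is static. Subtracting the hyperplanes, we see that the rescalings of $\cA$ converge to a selfsimilar flow that is invariant along the axis or static. Apply Lemma \ref{l:reg} to the dilations of $\cA$ by $t_\alpha^{-1/2}$, noting that $|z_{k_\alpha}|/\sqrt{t_\alpha}\le\vartheta^{-1/2}$. It shows that $(0,0,z_{k_\alpha},t_\alpha)$ is regular for large $\alpha$, contrary to Lemma \ref{l:sing}.
\end{proof}

\section{Estimates for $k$-convex mean curvature flows}

We use two known facts about the flow in Theorem \ref{t:convex}. First, the $\varepsilon$-regularity theorem \cite[Theorem 5.1]{CHN} provides $\eta>0$ such that $X\in\cS^{k-1}_{\eta,r/\eta}$ whenever $r_\cM(X)\le r$ and $r$ is small. Second, every blowup limit is a flow of boundaries of convex sets, and is smooth with multiplicity one until it becomes extinct \cite{W2,W4,HK}.

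\begin{proof}[Proof of Theorem \ref{t:convex}]
The regularity scale is bounded below at small times, and the support of the flow is compact. After rescaling, we may therefore work in one of finitely many unit balls, on whose doubles the flow is defined. Let $\kappa$ be the constant of Theorem \ref{t:sharp}(a) for $j=k-1$, and put $K=1/(\eta\kappa)$.

We claim that there are $r_*,c>0$ such that, for $X=(x,t)$ and $Y=(y,t)$ in $\cM$,
\begin{equation}\label{e:harnack}
0<r_\cM(X)\le r_*,\quad|x-y|\le2Kr_\cM(X)\quad\Longrightarrow\quad r_\cM(Y)\ge c\,r_\cM(X).
\end{equation}
Otherwise, blow up a sequence of counterexamples at $X_\alpha$, at the scales $r_\cM(X_\alpha)\to0$. The limit is smooth in $B_1$ and passes through the origin, so it is not extinct at time $0$. It is therefore smooth with multiplicity one at all points of that time. By Brakke's theorem the convergence is smooth there, a contradiction.

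Fix $t$. The points with $r_\cM>r_*$ contribute a bounded amount to the integral. The points with $r_\cM=0$ form a set of finite $\cH^{k-1}$-measure by Theorem \ref{t:sharp}(a), and this set is $M_t$-null. To each remaining point assign the dyadic radius $s_X\in[Kr_\cM(X),2Kr_\cM(X))$. Then $X\in\cS^{k-1}_{\eta,\kappa s_X}$, provided $r_*$ is small. Make a Vitali selection. By \eqref{e:harnack}, the area ratio bound and Theorem \ref{t:sharp}(a),
\[
\int_{\{0<r_\cM\le r_*\}}r_\cM^{-(n+1-k)}\,dM_t\le C\sum_as_a^{-(n+1-k)}M_t(B_{s_a}(x_a))\le C\sum_as_a^{k-1}\le C .
\]
The constant does not depend on $t$. Finally, $|A|\le r_\cM^{-1}$.
\end{proof}

{\small
\begin{thebibliography}{FWWZ}
\bibitem[AA]{AA} W. Allard and F. Almgren, The structure of stationary one dimensional varifolds with positive density, \emph{Invent. Math.} 34 (1976).
\bibitem[AL]{AL} U. Abresch and J. Langer, The normalized curve shortening flow and homothetic solutions, \emph{J. Differential Geom.} 23 (1986).
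\bibitem[AT]{AT} J. Azzam and X. Tolsa, Characterization of $n$-rectifiability in terms of Jones' square function: Part II, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem[Br]{Br} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem[CHN]{CHN} J. Cheeger, R. Haslhofer and A. Naber, Quantitative stratification and the regularity of mean curvature flow, \emph{Geom. Funct. Anal.} 23 (2013); arXiv:1207.3619.
\bibitem[CM]{CM} T. Colding and W. Minicozzi, The singular set of mean curvature flow with generic singularities, \emph{Invent. Math.} 204 (2016).
\bibitem[Ec]{Ec} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem[ES]{ES} L. C. Evans and J. Spruck, Motion of level sets by mean curvature I, \emph{J. Differential Geom.} 33 (1991).
\bibitem[FL]{FL} H. Fang and Y. Li, Volume estimates for the singular sets of mean curvature flows, arXiv:2504.09811.
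\bibitem[FWWZ]{FWWZ} H. Fu, W. Wang, K. Wu and Z. Zhang, Stratification and rectifiability of harmonic map flows via tangent measures, arXiv:2504.14880.
\bibitem[GGIS]{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains, \emph{Indiana Univ. Math. J.} 40 (1991).
\bibitem[GH]{GH} P. Gianniotis and R. Haslhofer, Diameter and curvature control under mean curvature flow, \emph{Amer. J. Math.} 142 (2020).
\bibitem[HJ]{HJ} Y. Huang and W. Jiang, The bounded diameter conjecture and sharp geometric estimates for mean curvature flow, arXiv:2510.17060.
\bibitem[HK]{HK} R. Haslhofer and B. Kleiner, Mean curvature flow of mean convex hypersurfaces, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem[Hu]{Hu} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, \emph{J. Differential Geom.} 31 (1990).
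\bibitem[I1]{I1} T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, \emph{Mem. Amer. Math. Soc.} 108 (1994).
\bibitem[I2]{I2} T. Ilmanen, Lectures on mean curvature flow and related equations, arXiv:2601.21952.
\bibitem[Ko]{Ko} R. Koirala, Parabolic rectifiable Reifenberg for measures, arXiv:2610.35809.
\bibitem[KT]{KT} K. Kasai and Y. Tonegawa, A general regularity theory for weak mean curvature flow, \emph{Calc. Var. PDE} 50 (2014).
\bibitem[LW]{LW} Y. T. Liu and M. Workman, Parabolic rectifiability of the Brakke flow, arXiv:2606.22441.
\bibitem[Ma]{Ma} P. Mattila, Parabolic rectifiability, tangent planes and tangent measures, \emph{Ann. Fenn. Math.} 47 (2022).
\bibitem[Mi]{Mi} M. Mi\'skiewicz, Discrete Reifenberg-type theorem, \emph{Ann. Acad. Sci. Fenn. Math.} 43 (2018).
\bibitem[NV1]{NV1} A. Naber and D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math.} 185 (2017).
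\bibitem[NV2]{NV2} A. Naber and D. Valtorta, The singular structure and regularity of stationary varifolds, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem[W1]{W1} B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, \emph{J. Reine Angew. Math.} 488 (1997).
\bibitem[W2]{W2} B. White, The nature of singularities in mean curvature flow of mean-convex sets, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem[W3]{W3} B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, \emph{Duke Math. J.} 148 (2009).
\bibitem[W4]{W4} B. White, Subsequent singularities in mean-convex mean curvature flow, \emph{Calc. Var. PDE} 54 (2015).
\end{thebibliography}
}

\end{document}
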